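\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}
\newtheorem{rems}[thm]{\textbf{Remarks}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Non-uniqueness in weak $L^2$]{Non-uniqueness for the two-dimensional Navier-Stokes equations with initial data in weak $L^{2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an explicit initial velocity in $L^{2,\infty}(\R^2)$, we construct infinitely many global solutions of the unforced Navier-Stokes equations. They are smooth for positive times and obey the scale-invariant bounds of the small data theory near time zero. Non-uniqueness persists in every planar domain, with the no-slip condition and compactly supported data. The proof is not computer-assisted.
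\end{abstract}

\maketitle

\section{Introduction}

This paper concerns uniqueness for the Navier-Stokes equations in a domain $\Omega\subset\R^2$:
\begin{equation*}
\begin{aligned}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \D u&=0 &&\text{in }\Omega\times(0,\infty),\\
u&=0&&\text{on }\partial\Omega\times(0,\infty),\\
u&=u_0&&\text{at }t=0.
\end{aligned}\tag{1.1}
\end{equation*}
Every solenoidal $u_0\in L^2$ generates exactly one solution in the energy class \cite{Leray}, \cite{La}. The $L^2$-norm is invariant under the scaling $u_0\mapsto\lambda u_0(\lambda\,\cdot)$. So is the norm of the slightly larger space $L^{2,\infty}$ (weak $L^2$), which admits singularities of order $|x|^{-1}$.

In $L^{2,\infty}$, uniqueness is known under additional conditions. For $\Omega=\R^2$, Kato's contraction argument gives uniqueness among mild solutions with
\begin{equation*}
\lim_{t\to0}t^{\frac14}\|u(t)-e^{t\Delta}u_0\|_{L^4}=0,\tag{1.2}
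\end{equation*}
provided that $\limsup_{t\to0}t^{1/4}\|e^{t\Delta}u_0\|_{L^4}$ is small. This covers small data in $L^{2,\infty}$ \cite{Ba}. It also covers all data in the Lorentz spaces $L^{2,q}$, $q<\infty$, for which the solutions are global \cite{GP}. In exterior domains, Kozono and Yamazaki \cite{KY} proved global well-posedness in $L^{2,\infty}$ when the local singularities of $u_0$ are small. Large singularities are allowed in $\R^2$ if the initial vorticity is a finite measure, by the theorem of Gallagher and Gallay \cite{GG}. To our knowledge, it has remained open whether uniqueness holds for general data in $L^{2,\infty}$.

We show that it does not. With $x^\perp=(-x_2,x_1)$ and two parameters $\kappa,\sigma>0$, set
\begin{equation*}
u_*(x)=\sigma\cos(\kappa\log|x|)\,\frac{x^\perp}{|x|^2}.\tag{1.3}
\end{equation*}
This field is solenoidal, belongs to $L^{2,\infty}(\R^2)$, and is invariant under the scaling with the factor $\lambda=e^{2\pi/\kappa}$. We call a field of the form $g(|x|)x^\perp$ \emph{circular}. The heat flow $v=e^{t\Delta}u_*$ is circular. Hence $v\cdot\nabla v$ is a gradient, and $v$ is one solution of (1.1) in $\R^2$.

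By a solution we mean a solenoidal $u\in L^2_{\rm loc}(\Omega\times[0,\infty))$ such that
\[
\int_0^\infty\!\!\int_\Omega\big(u\cdot(\partial_t\phi+\Delta\phi)+u\otimes u:\nabla\phi\big)\dd x\dd t=-\int_\Omega u_0\cdot\phi(\cdot,0)\dd x
\]
for all solenoidal $\phi\in C_c^\infty(\Omega\times[0,\infty))$. We write $L^2_\sigma$ and $H^1_{0,\sigma}$ for the closures in $L^2$ and $H^1$ of the solenoidal fields in $C_c^\infty(\Omega)$. The second space encodes the boundary condition. The energy class is
\[
\E(s,T)=C([s,T];L^2_\sigma)\cap L^2(s,T;H^1_{0,\sigma}).
\]

\begin{thm}
There is $\kappa_0>0$, and for each $\kappa\ge\kappa_0$ there is $\sigma_0>0$, with the following property. If $\sigma\ge\sigma_0$, then (1.1) with $\Omega=\R^2$ and $u_0=u_*$ has solutions $u^\varepsilon\in C^\infty(\R^2\times(0,\infty))$, $\varepsilon\in\R$, no two of which agree on any time interval $(0,\delta)$. We have $u^0=e^{t\Delta}u_*$. Each $w^\varepsilon=u^\varepsilon-e^{t\Delta}u_*$ belongs to $\E(0,T)$ for all $T>0$ and satisfies
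\begin{equation*}
\|w^\varepsilon(t)\|_{L^2}+t^{\frac14}\|w^\varepsilon(t)\|_{L^4}+t^{\frac12}\|w^\varepsilon(t)\|_{L^\infty}=O(t)\quad\text{as }t\to0.\tag{1.4}
\end{equation*}
\end{thm}

In particular, the $u^\varepsilon$ are mild solutions satisfying (1.2). The quantities $\|u^\varepsilon\|_{L^{2,\infty}}$, $t^{1/4}\|u^\varepsilon\|_{L^4}$ and $t^{1/2}\|u^\varepsilon\|_{L^\infty}$ stay bounded as $t\to0$. Thus, in the scale $L^{2,q}$, uniqueness in the class (1.2) fails exactly at $q=\infty$.

\begin{rem}
(Earlier non-uniqueness results) Jia and \v{S}ver\'ak \cite{JS} showed in three dimensions that suitable instabilities of a self-similar solution would imply non-uniqueness. Numerical evidence was given in \cite{GS}, and a computer-assisted proof was announced by Hou, Wang and Yang \cite{HWY}. With an external force, this scenario was realized by Vishik \cite{V} for the planar Euler equations and by Albritton, Bru\'e and Colombo \cite{ABC} for the three-dimensional Navier-Stokes equations. The force allows one to choose the unstable profile freely.

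The work closest to ours is that of Albritton, Guillod, Korobkov and Ren \cite{AGKR}. They constructed planar self-similar solutions for large data homogeneous of degree $-1$ (see also Gui, Liu and Xie \cite{GLX}). They observed non-uniqueness numerically, and pointed out the interest of a non-uniqueness theory that does not rely on computation. Theorem 1.1 provides one for discretely self-similar data. It does not decide their question for exactly homogeneous data.

In other classes, non-uniqueness is known by different mechanisms. Cheskidov and Luo \cite{CL} obtained non-unique weak solutions in $C_tL^p(\mathbb{T}^2)$, $p<2$, by convex integration. Coiculescu and Palasek \cite{CP} obtained two solutions, smooth for $t>0$, from a datum in the large critical space $BMO^{-1}(\mathbb{T}^3)$. Related constructions which include two dimensions are in \cite{CDP}, \cite{MNY}. As far as we know, none of these gives solutions bounded in $L^{2,\infty}$.
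\end{rem}

The phenomenon is caused by the singularity at the origin alone. It depends neither on the slow decay of $u_*$ nor on the absence of a boundary.

\begin{thm}
Let $\Omega\subset\R^2$ be any domain containing the origin, and let $\kappa,\sigma$ be as in Theorem 1.1. There is a radial $\chi\in C_c^\infty(\Omega)$, equal to one near the origin, such that (1.1) with $u_0=\chi u_*$ has solutions $u^\varepsilon$, $\varepsilon\in\R$, no two of which agree on any time interval $(0,\delta)$. They belong to $\E(s,T)$ and satisfy the energy equality on $[s,T]$ for all $0<s<T$. Moreover,
\[
\sup_{t>0}\|u^\varepsilon(t)\|_{L^{2,\infty}}<\infty,\qquad \limsup_{t\to0}t^{\frac14}\|u^\varepsilon(t)\|_{L^4}<\infty.
\]
As $t\to0$, we have $\|u^\varepsilon(t)-u^{0}(t)\|_{L^2}=O(t)$, and $u^\varepsilon(t)\to u_0$ in $L^p$ on bounded subsets of $\Omega$ for $1\le p<2$.
\end{thm}

For exterior domains, this shows that uniqueness can fail once the smallness condition of \cite{KY} is dropped.

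\medskip

We now describe the argument. Its framework is the one by which Abe \cite{Abe} solved the exterior problem for non-decaying data; splittings of this kind go back to Calder\'on \cite{Ca}. One subtracts the linear flow $v$ of the datum. Although $u$ and $v$ have infinite energy, $w=u-v$ has finite energy and solves the perturbed system
\begin{equation*}
\partial_tw-\Delta w+v\cdot\nabla w+w\cdot\nabla v+w\cdot\nabla w+\nabla\pi=-v\cdot\nabla v,\qquad w(0)=0.\tag{1.5}
\end{equation*}
In \cite{Abe} the linear flow is bounded, and Gronwall's inequality controls the energy of $w$ from time zero. For the datum (1.3), the right-hand side of (1.5) is a gradient, but we only have $\|\nabla v\|_{L^\infty}\le N/t$. The same estimate then reads
\begin{equation*}
\|w(t)\|_{L^2}\le(t/s)^{N}\|w(s)\|_{L^2},\qquad 0<s<t.\tag{1.6}
\end{equation*}
It still continues every solution for all time, but it leaves room for solutions of size $t^a$. We prove that such solutions exist, working throughout in the energy space of $w$.

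The main point is the choice of (1.3). For large $\kappa$, the flow $v(t)$ is a train of thin counter-rotating rings located at $|x|\sim\kappa\sqrt t$. In similarity variables the envelope of the train is fixed, and only its phase depends on time. Oscillating shear flows are known to be unstable to long waves \cite{MS}, and the large frequency limit can be studied by averaging \cite{BFY}. In our case the averaged Rayleigh equation does not contain the phase. We therefore obtain an inviscid instability, with one and the same spectral gap, for \emph{all} phases.

We then take $\sigma$ large. As in \cite{V}, \cite{ABC}, this makes viscosity and the similarity drift small relative to the inviscid terms. It also makes the phase vary slowly. A cone argument, modelled on slowly varying ordinary differential equations \cite{Co}, shows that the linearized flow grows like a power of $t$. The passage from a fastest growing mode to nonlinear solutions follows the strategy of \cite{JS}, \cite{ABC}. That this strategy survives in a domain was shown for the forced three-dimensional problem in \cite{ABC2}. Here the energy identity gives a short proof.

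The plan is as follows. Section 2 describes $v$ and the energy theory of the perturbed system. Section 3 treats the inviscid operator with frozen phase. Section 4 produces the growing mode, and Section 5 the nonlinear solutions. Theorems 1.1 and 1.3 are deduced in Section 6. Appendix A contains the asymptotics of the profile of $v$.

\section{The linear flow and the perturbed system}

We first write $v=e^{t\Delta}u_*$ in similarity form. We then collect the estimates for finite energy perturbations. We abbreviate $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\nabla^\perp=(-\partial_2,\partial_1)$, and we write $B_R$ for the disk of radius $R$ about the origin. Functions on $\Omega$ are extended by zero. Constants may depend on $\kappa$ and $\sigma$, except where the limit $\kappa\to\infty$ is taken.

\subsection{The profile}

\begin{lem}
There is a smooth bounded function $Z_\kappa:[0,\infty)\to\mathbb{C}$, with $rZ_\kappa'(r)\to0$ as $r\to0$ and as $r\to\infty$, such that
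\begin{equation*}
v(x,t)=\frac{\sigma}{\ell^2}\,g_{\kappa\log\ell}\Big(\frac{|x|}{\ell}\Big)x^\perp,\qquad \ell=\kappa\sqrt t,\quad g_\varphi=\re(e^{i\varphi}Z_\kappa).\tag{2.1}
\end{equation*}
We have
\begin{equation*}
|v|\le\frac{C}{|x|+\sqrt t},\qquad|\nabla v|\le\frac{C}{|x|^2+t}.\tag{2.2}
\end{equation*}
Moreover, with $\rho(r)=r^{-2}e^{-1/r^2}$,
\begin{equation*}
\lim_{\kappa\to\infty}\ \sup_{r>0}\big|Z_\kappa(r)-\rho(r)r^{i\kappa}\big|=0.\tag{2.3}
\end{equation*}
\end{lem}

\begin{proof}
Let $\alpha=1-i\kappa/2$, so that $u_*=\sigma\re(|x|^{-2\alpha})x^\perp$. We use
\begin{gather*}
|x|^{-2\alpha}=\frac1{\Gamma(\alpha)}\int_0^\infty k^{\alpha-1}e^{-k|x|^2}\dd k,\\
e^{t\Delta}\big(e^{-k|x|^2}x^\perp\big)=(1+4kt)^{-2}e^{-k|x|^2/(1+4kt)}x^\perp.
\end{gather*}
The substitution $y=4kt/(1+4kt)$ gives $v=\sigma\re Z(|x|,t)\,x^\perp$, where
\begin{equation*}
Z(r,t)=\frac{(4t)^{-\alpha}}{\Gamma(\alpha)}\int_0^1y^{\alpha-1}(1-y)^{1-\alpha}e^{-yr^2/4t}\dd y.\tag{2.4}
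\end{equation*}
Put $Z_\kappa=Z(\cdot,\kappa^{-2})$. Then $Z(r,t)=\ell^{-2+i\kappa}Z_\kappa(r/\ell)$, which is (2.1). Since $|y^{\alpha-1}(1-y)^{1-\alpha}|=1$, we have $|Z|+r|\partial_rZ|\le C/(r^2+t)$ and $r|\partial_rZ|\le Cr^2/t^2$. This proves everything except (2.3), for which see Appendix A.
\end{proof}

\subsection{Energy estimates}

Let $\Omega$ be any domain and let $b$ be a smooth real solenoidal field on $\R^2\times(0,\infty)$. We consider the linearized system
\begin{equation*}
\partial_tw-\Delta w+\D(b\otimes w+w\otimes b)+\nabla\pi=\D F\tag{2.5}
\end{equation*}
and the perturbed system
\begin{equation*}
\partial_tw-\Delta w+\D(b\otimes w+w\otimes b+w\otimes w)+\nabla\pi=\D F.\tag{2.6}
\end{equation*}
Both are understood in the energy class, against solenoidal test fields in $\Omega$. In (2.5) we allow complex $w$. Note that a field $\nabla^\perp E$ has the form $\D F$, where $F$ is antisymmetric with entries $\pm E$.

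\begin{prop}
Suppose that $t^{1/2}\|b\|_\infty+t\|\nabla b\|_\infty\le N$ on $(0,T]$. Let $0<s<T$ and $F\in L^2(s,T;L^2)$. For given $w(s)\in L^2_\sigma$, each of (2.5) and (2.6) has a unique solution in $\E(s,T)$. It satisfies
\begin{gather*}
\frac{\rm d}{{\rm d}t}\|w\|_2^2+2\|\nabla w\|_2^2=-2\re\int\big((w\cdot\nabla b)\cdot\bar w+F:\nabla\bar w\big)\dd x,\tag{2.7}\\
\|w(t)\|_2^2+\int_s^t\|\nabla w\|_2^2\le\Big(\frac ts\Big)^{2N}\Big(\|w(s)\|_2^2+\int_s^t\|F\|_2^2\Big).\tag{2.8}
\end{gather*}
For (2.5) and $2s\le t\le T$ we also have, with $C=C(N)$,
\begin{equation*}
t^{\frac14}\|w(t)\|_4\le C\sup_{t/2\le t'\le t}\big(\|w(t')\|_2+t^{\frac12}\|F(t')\|_2\big).\tag{2.9}
\end{equation*}
\end{prop}

\begin{proof}
On $[s,T]$ the fields $b$ and $\nabla b$ are bounded. Existence, uniqueness and (2.7) therefore follow as in the case $b=0$ \cite[Chapters IV and V]{Sohr}. The only property of the domain that is used is Ladyzhenskaya's inequality $\|f\|_4^2\le C\|f\|_2\|\nabla f\|_2$ on $H^1_0$, which always holds. The right-hand side of (2.7) is at most $2Nt^{-1}\|w\|_2^2+\|F\|_2^2+\|\nabla w\|_2^2$. This gives (2.8), as in \cite[Lemma 4.3]{Abe}.

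Let $S(t)$ be the Stokes semigroup and $\p$ the Helmholtz projection on $L^2$. The spectral theorem gives $\|\nabla S(t)f\|_2\le t^{-1/2}\|f\|_2$. By duality and Ladyzhenskaya's inequality,
\[
\|S(t)f\|_4\le Ct^{-\frac14}\|f\|_2,\qquad\|S(t)\p\D F\|_4\le Ct^{-\frac34}\|F\|_2.
\]
Duhamel's formula on $[t/2,t]$, with the source $F-b\otimes w-w\otimes b$, yields (2.9).
\end{proof}

For $\Omega=\R^2$, $b=v$ and $F=0$, we denote the solution operator of (2.5) on the complexified space $L^2_\sigma(\R^2)$ by $U(t,s)$. The next statement will be used twice.

\begin{prop}
Let $\Lambda>1$. Suppose that every disk is contained in $\Omega_n$ for large $n$, and that $b_n-v\to0$ in $L^\infty(1,\Lambda;W^{1,\infty})$. Let $w_n$ solve (2.5) in $\Omega_n\times(1,\Lambda)$ with $b=b_n$ and $F=0$. If $w_n(1)\rightharpoonup f$ in $L^2(\R^2)$, then $w_n\to U(\cdot,1)f$ weakly in $L^2(1,\Lambda;H^1)$ and strongly in $L^2(B_R\times(1,\Lambda))$ for every $R$.
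\end{prop}

\begin{proof}
By (2.8), $w_n$ is bounded in $L^\infty L^2\cap L^2H^1$. For solenoidal $\phi\in C_c^\infty(\R^2)$, the equation shows that the functions $t\mapsto\int w_n\cdot\phi$ are equicontinuous for large $n$. Such $\phi$ are dense in $L^2_\sigma(\R^2)$. Hence, along a subsequence, $w_n(t)\rightharpoonup w(t)$ in $L^2$ for every $t$.

A spatial mollification at scale $\delta$ changes $w_n$ by at most $C\delta$ in $L^2L^2$. For fixed $\delta$, the mollified sequence converges pointwise and boundedly. This proves the strong local convergence. The limit is a solution of (2.5) in $\R^2$ in the energy class, with $b=v$ and $w(1)=f$. By uniqueness it equals $U(\cdot,1)f$, and the whole sequence converges.
\end{proof}

\section{Instability of the frozen profiles}

This section deals with the Euler equations linearized at the steady flow $V_\varphi=g_\varphi(|x|)x^\perp$. We find a spectral gap in the right half plane which does not depend on $\varphi$.

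Let $(r,\theta)$ be polar coordinates. In this section $s=\log r$, radial functions are regarded as functions of $s$, and a prime denotes ${\rm d}/{\rm d}s$. For an integer $m\ge2$, let
\[
H=\big\{W=\nabla^\perp(\psi(s)e^{im\theta})\ \big|\ \psi\in H^1(\R)\big\},\qquad\|W\|_2^2=2\pi\int_\R\big(|\psi'|^2+m^2|\psi|^2\big)\dd s.
\]
This is the closed subspace of $L^2_\sigma(\R^2)$ on which the rotation by an angle $\vartheta$ acts as multiplication by $e^{im\vartheta}$. For $W\in H$ we have $x^\perp\cdot\nabla W=imW+W^\perp$. Thus the linearized Euler operator on $H$ is
\begin{equation*}
\begin{aligned}
L_\varphi W&=-\p(V_\varphi\cdot\nabla W+W\cdot\nabla V_\varphi)\\
&=-\p(img_\varphi W+2g_\varphi W^\perp)+K_\varphi W,\qquad K_\varphi W=-\p(g_\varphi'W_re_\theta).
\end{aligned}\tag{3.1}
\end{equation*}
The first term is bounded and skew-adjoint. The operator $K_\varphi$ is compact. Indeed, $\|g_\varphi'W_r\|_2^2=2\pi m^2\int|g_\varphi'\psi|^2\dd s$, and $g_\varphi'\to0$ as $s\to\pm\infty$. By the analytic Fredholm theorem, the spectrum of $L_\varphi$ in the open right half plane consists of isolated eigenvalues of finite algebraic multiplicity. Both $L_\varphi$ and $K_\varphi$ are norm continuous and $2\pi$-periodic in $\varphi$.

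\begin{thm}
There exist $m\ge2$, $\gamma>0$ and $\kappa_0>0$ such that, for all $\kappa\ge\kappa_0$ and $\varphi\in\R$, the spectrum of $L_\varphi$ does not meet the line $\{\re\mu=m\gamma\}$ and does meet the half plane $\{\re\mu>m\gamma\}$.
\end{thm}

We write the eigenvalue problem as a system in which no derivative of $g_\varphi$ appears, and then average its coefficients. For $\im c>0$, define bounded operators from $H^{1/2}(\R;\mathbb{C}^2)$ to $H^{-1/2}(\R;\mathbb{C}^2)$ by
\begin{align*}
\T_{\kappa,\varphi}(c)&=\frac{\rm d}{{\rm d}s}-\begin{pmatrix}1&h^{-2}\\(m^2-1)h^2&-1\end{pmatrix},\qquad h=1-\frac{g_\varphi}{c},\\
\T_\infty(c)&=\frac{\rm d}{{\rm d}s}-\begin{pmatrix}1&p\\(m^2-1)q&-1\end{pmatrix},
\end{align*}
where
\[
p=\frac1{2\pi}\int_0^{2\pi}\Big(1-\frac{\rho\cos\vartheta}{c}\Big)^{-2}\dd\vartheta,\qquad q=\frac1{2\pi}\int_0^{2\pi}\Big(1-\frac{\rho\cos\vartheta}{c}\Big)^{2}\dd\vartheta.
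\]
For real $g$ we have $|1-g/c|\ge\im c/|c|$. Hence the coefficients are bounded, and both operators are analytic in $c$. We need three facts.

\begin{prop}
For $\im c>0$, the number $-imc$ is an eigenvalue of $L_\varphi$ if and only if $\T_{\kappa,\varphi}(c)$ has a non-trivial kernel.
\end{prop}

\begin{prop}
As $\kappa\to\infty$, $\T_{\kappa,\varphi}(c)\to\T_\infty(c)$ in operator norm, uniformly for $\varphi\in\R$ and for $c$ in compact subsets of $\{\im c>0\}$.
\end{prop}

\begin{prop}
There exist $m\ge2$ and $\gamma_*>0$ such that $\T_\infty(i\gamma_*)$ has a non-trivial kernel.
\end{prop}

Granting them for the moment, we derive the theorem.

\begin{proof}[Proof of Theorem 3.1]
Fix $m$ and $\gamma_*$ from Proposition 3.4. Let $\T_0$ be the operator obtained by setting $p=q=1$. Its matrix is constant with eigenvalues $\pm m$, so $\T_0$ is invertible by the Fourier transform. Since $\rho\to0$ as $s\to\pm\infty$, the operator $\T_\infty(c)-\T_0$ is compact. Thus $\T_\infty(c)$ is Fredholm of index zero.

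By (2.3), $|g_\varphi|\le1$ for large $\kappa$. Hence there is $C_0=C_0(m)$ such that $\T_{\kappa,\varphi}(c)$ and $\T_\infty(c)$ are invertible for $|c|\ge C_0$, being close to $\T_0$. By the analytic Fredholm theorem, the set $\Sigma$ where $\T_\infty$ is not invertible is discrete in $\{\im c>0\}$. Choose $\gamma\in(0,\gamma_*)$ such that the line $\{\im c=\gamma\}$ misses $\Sigma$. Apply Proposition 3.3 on the part of this line where $|c|\le C_0$. It follows that $\T_{\kappa,\varphi}$ is invertible on the whole line, for large $\kappa$ and all $\varphi$.

Next take a closed disk $\mathcal D\subset\{\im c>\gamma\}$ centered at $i\gamma_*$ whose boundary misses $\Sigma$. For large $\kappa$ and all $\varphi$, the operator $\T_{\kappa,\varphi}$ is Fredholm of index zero on $\mathcal D$. On $\partial\mathcal D$ it satisfies $\|\T_{\kappa,\varphi}^{-1}\|\le C_1$, with $C_1$ independent of $\kappa$ and $\varphi$. We may also assume that $\|\T_{\kappa,\varphi}(i\gamma_*)-\T_\infty(i\gamma_*)\|<1/C_1$. If $\T_{\kappa,\varphi}$ were invertible throughout $\mathcal D$, the maximum principle would give $\|\T_{\kappa,\varphi}(i\gamma_*)^{-1}\|\le C_1$. Then $\T_\infty(i\gamma_*)$ would be invertible, which is false. So $\T_{\kappa,\varphi}(c)$ has a non-trivial kernel for some $c\in\mathcal D$.

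Since $\re(-imc)=m\im c$, both assertions follow from Proposition 3.2.
\end{proof}

\begin{proof}[Proof of Proposition 3.2]
We drop the index $\varphi$. An element of $H$ whose curl vanishes off the origin is zero, because $\psi''=m^2\psi$ has no non-zero solution in $H^1(\R)$. Hence $LW=-imcW$ is equivalent to its curl on $\R^2\setminus\{0\}$. The vorticity of $V$ is $2g+g'$, so this curl is the Rayleigh equation
\[
(g-c)(\psi''-m^2\psi)=(g''+2g')\psi.
\]
We use Howard's substitution $\psi=hy$ \cite{Ho}, which preserves $H^1(\R)$. The equation becomes $(h^2y')'-(h^2)'y=m^2h^2y$, that is,
\[
\big(h^2(y'-y)\big)'+h^2(y'-y)=(m^2-1)h^2y.
\]
This says that $Y=(y,h^2(y'-y))$ solves $\T_{\kappa,\varphi}(c)Y=0$. A solution of this system which lies in $L^2$ lies in $H^1$, and it vanishes if its first component does. The equivalence follows.
\end{proof}

\begin{proof}[Proof of Proposition 3.3]
It is enough to consider sequences $\kappa_n\to\infty$, $\varphi_n\in\R$ and $c_n\to c$ with $\im c>0$. The operator $\T_{\kappa_n,\varphi_n}(c_n)-\T_\infty(c)$ is multiplication by a matrix $E_n(s)$. By (2.3),
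\[
g_{\varphi_n}=\rho\cos(\kappa_ns+\varphi_n)+o(1)\quad\text{uniformly on }\R.
\]
Hence $E_n$ is bounded in $L^\infty$ and tends to zero weakly-star. Also, $\limsup_n\sup_{|s|>R}|E_n|$ tends to zero as $R\to\infty$.

Let $Y$ and $\tilde Y$ range over the unit ball of $H^{1/2}$. By Rellich's theorem, the products $Y_j\tilde Y_k$ form a precompact subset of $L^1(-R,R)$. So $\int_{-R}^RE_nY\cdot\tilde Y\dd s\to0$ uniformly in $Y,\tilde Y$. The integral over $|s|>R$ is at most $\sup_{|s|>R}|E_n|$. We let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition 3.4]
For $-1<k<1$, the mean of $(1+k\cos\vartheta)^{-2}$ is $(1-k^2)^{-3/2}$. By analytic continuation the same holds for imaginary $k$. For $c=i\eta$ with $\eta>0$, the coefficients are therefore real:
\[
p=\Big(1+\frac{\rho^2}{\eta^2}\Big)^{-\frac32}\in(0,1],\qquad q=1-\frac{\rho^2}{2\eta^2}.
\]
For real $y\in H^1(\R)$, set
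\begin{align*}
Q_\eta[y]&=\int_\R\big(p^{-1}(y'-y)^2+(m^2-1)qy^2\big)\dd s\\
&=\int_\R\big(y'^2+m^2y^2+(p^{-1}-1)(y'-y)^2\big)\dd s-\frac{m^2-1}{2\eta^2}\int_\R\rho^2y^2\dd s.\tag{3.2}
\end{align*}
Let $e(\eta)$ be the infimum of $Q_\eta$ under the constraint $\|y\|_{L^2}=1$. By (3.2), almost minimizers are bounded in $H^1$, locally uniformly in $\eta$. Hence $e$ is continuous.

The maximum of $\rho$ is $e^{-1}$, attained at $s=0$. For $\eta=1$ we have $q>0$, so $e(1)\ge1$. For $\eta=1/4$ we have $q=1-8e^{-2}<0$ at $s=0$. Fix $y\ne0$ supported where this $q$ is negative. Since $p$ and $q$ do not depend on $m$, we get $Q_{1/4}[y]<0$ for large $m$. Fix such an $m$. Then $e(\gamma_*)=0$ for some $\gamma_*\in(1/4,1)$.

Let $y$ be a weak $H^1$-limit of a minimizing sequence for $\eta=\gamma_*$. The first integral in (3.2) is weakly lower semicontinuous, and it is at least $m^2$ along the sequence. The second integral is weakly continuous. It follows that $y\ne0$ and $Q_{\gamma_*}[y]\le0$. Since $Q_{\gamma_*}\ge0$, the function $y$ is a minimizer and satisfies
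\[
\big(p^{-1}(y'-y)\big)'+p^{-1}(y'-y)=(m^2-1)qy.
\]
So $(y,p^{-1}(y'-y))\in H^1$ lies in the kernel of $\T_\infty(i\gamma_*)$.
\end{proof}

\section{Growing solutions of the linearized system}

From now on $m$, $\gamma$ and $\kappa\ge\kappa_0$ are fixed, and $\lambda=e^{2\pi/\kappa}$. We restore the viscosity and the motion of the phase. Throughout this section, (2.5) is taken with $\Omega=\R^2$, $b=v$ and $F=0$.

\begin{thm}
There is $\sigma_0$ such that for $\sigma\ge\sigma_0$ there exist $a\ge1$ and a real solution $z\in\E(0,1)$ of (2.5) with
\begin{gather*}
\|U(t,s)\|\le C_\delta(t/s)^{a+\delta}\quad\text{for }0<s\le t\text{ and }\delta>0,\tag{4.1}\\
\|z(t)\|_2+t^{\frac14}\|z(t)\|_4\le Ct^a,\tag{4.2}\\
\limsup_{t\to0}t^{-a}\|z(t)\|_{L^2(B_1)}>0.\tag{4.3}
\end{gather*}
\end{thm}

The essential step is a lower bound for the growth.

\begin{lem}
For all sufficiently large $\sigma$, (2.5) has a solution on $t\ge\kappa^{-2}$ with
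\[
\limsup_{t\to\infty}t^{-m\gamma\sigma/\kappa^2}\|w(t)\|_2>0.
\]
\end{lem}

We look for this solution in the invariant subspace $H$. Put
\[
\nu=\frac{\kappa^2}{\sigma},\qquad\ell=\kappa\sqrt t=e^{\nu\tau/2},\qquad w(x,t)=\frac1\ell W\Big(\frac x\ell,\tau\Big).
\]
This change of variables preserves the $L^2$-norm. By (2.1), it turns (2.5) into the case $\varphi=0$ of
\begin{equation*}
\partial_\tau W=\nu JW+L_{\varphi+\nu\kappa\tau/2}W,\qquad J=\kappa^{-2}\Delta+\tfrac12(x\cdot\nabla+1).\tag{4.4}
\end{equation*}
The semigroup $e^{\tau J}$ is a heat operator composed with a unitary dilation. Both it and its adjoint are strongly continuous contraction semigroups on $H$. Let $\U_{\nu,\varphi}(\tau)$ be the solution operator of (4.4) from time $0$ to time $\tau$. The term $\nu J$ is a singular perturbation, and the following substitute for norm convergence is what we need.

\begin{prop}
Let $\nu_n\to0$, $\varphi_n\to\varphi$ and $W_n\rightharpoonup W$ in $H$. For each $\tau_0>0$,
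\[
\U_{\nu_n,\varphi_n}(\tau_0)W_n=e^{\tau_0L_\varphi}W+R_n,
\]
where $R_n\rightharpoonup0$ and $\limsup\|R_n\|_2\le\limsup\|W_n\|_2$.
\end{prop}

\begin{proof}
Write $\U_n=\U_{\nu_n,\varphi_n}$. Iterating Duhamel's formula expands $\U_n(\tau)$ into a series. The $k$-th term is an integral of products of operators $e^{\nu_n\tau'J}$ and $L_{\varphi_n+\nu_n\kappa\tau'/2}$, and its norm is at most $(C\tau)^k/k!$. These factors converge strongly, together with their adjoints, to $I$ and $L_\varphi$ respectively. By dominated convergence, $\U_n(\tau)\to e^{\tau L_\varphi}$ strongly, and likewise for the adjoints.

Consequently $X_n(\tau)=\U_n(\tau)(W_n-W)$ tends weakly to zero for every $\tau$, and $R_n-X_n(\tau_0)\to0$ in norm. By (2.7) and (3.1),
\[
\|X_n(\tau_0)\|_2^2\le\|W_n-W\|_2^2+2\int_0^{\tau_0}\|K_{\varphi_n+\nu_n\kappa\tau/2}X_n\|_2\,\|X_n\|_2\dd\tau.
\]
The integrand is bounded, and it tends to zero pointwise because $K_\varphi$ is compact. Finally, $\|W_n-W\|_2^2=\|W_n\|_2^2-\|W\|_2^2+o(1)$.
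\end{proof}

\begin{proof}[Proof of Lemma 4.2]
Let $\Pi_\varphi$ be the Riesz projection of $L_\varphi$ for the spectrum in $\{\re\mu>m\gamma\}$. By Theorem 3.1 it is non-zero, of finite rank, periodic and norm continuous in $\varphi$. By compactness of the circle of phases, a fixed strip around $\{\re\mu=m\gamma\}$ is free of spectrum for all $\varphi$. The Dunford integrals over the two sides of this strip then give $\tau_0>0$, independent of $\varphi$, such that with $G=e^{m\gamma\tau_0}>1$,
\begin{equation*}
\begin{aligned}
\|e^{\tau_0L_\varphi}W\|_2&\ge4G\|W\|_2&&\text{if }\Pi_\varphi W=W,\\
\|e^{\tau_0L_\varphi}W\|_2&\le G\|W\|_2&&\text{if }\Pi_\varphi W=0.
\end{aligned}\tag{4.5}
\end{equation*}
Define the cones
\[
\mathcal C_\varphi=\big\{W\in H\ \big|\ \|(I-\Pi_\varphi)W\|_2\le\|\Pi_\varphi W\|_2\big\}.
\]
We claim that for small $\nu$, all $\varphi$ and all $W\in\mathcal C_\varphi$, the vector $\tilde W=\U_{\nu,\varphi}(\tau_0)W$ and the phase $\tilde\varphi=\varphi+\nu\kappa\tau_0/2$ satisfy
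\begin{equation*}
\tilde W\in\mathcal C_{\tilde\varphi},\qquad\|\Pi_{\tilde\varphi}\tilde W\|_2\ge G\|\Pi_\varphi W\|_2.\tag{4.6}
\end{equation*}
Otherwise (4.6) fails along sequences $\nu_n\to0$, $\varphi_n\to\varphi$ and $W_n\in\mathcal C_{\varphi_n}$ with $\|\Pi_{\varphi_n}W_n\|_2=1$. Since $\|W_n\|_2\le2$, we may assume that $W_n\rightharpoonup W$. As $\Pi_\varphi$ has finite rank, $\|\Pi_\varphi W\|_2=1$ and $\|(I-\Pi_\varphi)W\|_2\le1$. For the same reason, the remainder in Proposition 4.3 satisfies $\Pi_{\tilde\varphi_n}R_n\to0$. Hence (4.5) gives
\[
\lim\|\Pi_{\tilde\varphi_n}\tilde W_n\|_2\ge4G,\qquad\limsup\|(I-\Pi_{\tilde\varphi_n})\tilde W_n\|_2\le G+2\le3G.
\]
So (4.6) holds for large $n$, a contradiction.

Now start from a non-zero vector in the range of $\Pi_0$ and apply (4.6) repeatedly. The resulting solution satisfies $\|W(k\tau_0)\|_2\ge cG^k$ for all $k\ge0$. Since $e^{m\gamma\tau}=(\kappa^2t)^{m\gamma/\nu}$, this is the assertion.
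\end{proof}

\begin{proof}[Proof of Theorem 4.1]
Take $\sigma_0\ge\kappa^2/(m\gamma)$ so large that Lemma 4.2 applies. We now work on the whole of $L^2_\sigma(\R^2)$. The operator $(Df)(x)=\lambda f(\lambda x)$ is unitary. Since $v(x,t)=\lambda v(\lambda x,\lambda^2t)$, we have $DU(\lambda^2t,\lambda^2s)=U(t,s)D$. Set $M=DU(\lambda^2,1)$. Then
\[
\|U(\lambda^{2(j+k)},\lambda^{2j})\|=\|M^k\|\quad\text{for }j\in\mathbb{Z},\ k\ge0.
\]
By (2.8) and the spectral radius formula, $\|U(t,s)\|\le C(t/s)^{a'}$ whenever $\lambda^{2a'}$ exceeds the spectral radius of $M$. In view of Lemma 4.2, this radius equals $\lambda^{2a}$ for some $a\ge m\gamma\sigma/\kappa^2\ge1$. This proves (4.1).

The operator $U(\lambda^2,1)-e^{(\lambda^2-1)\Delta}$ is compact. To see this, let $f_n\rightharpoonup0$ and $w_n=U(\cdot,1)f_n$. By Proposition 2.3 and (2.2), $v\otimes w_n\to0$ in $L^2(1,\lambda^2;L^2)$. The difference $w_n-e^{(t-1)\Delta}f_n$ solves the Stokes system with zero initial value and source $-\D(v\otimes w_n+w_n\otimes v)$. By the energy inequality it tends to zero in $L^2$.

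Thus $M$ is a contraction plus a compact operator, and its spectrum outside the closed unit disk consists of eigenvalues. Take $f\ne0$ with $Mf=\mu f$ and $|\mu|=\lambda^{2a}$. The solution $z(t)=U(t,1)f$ satisfies $Dz(\lambda^2t)=\mu z(t)$ for $t\ge1$. This relation extends it to a solution for all $t>0$. Apply (2.8) and (2.9) on one period, say $2\le t\le2\lambda^2$, and rescale. We obtain (4.2), and also $z\in\E(0,1)$ because $a>0$. Finally $z(\lambda^{-2n})=\mu^{-n}D^nf$, and $\|D^nf\|_{L^2(B_1)}\to\|f\|_2$. Hence (4.3) holds for $z$, and therefore for its real or its imaginary part.
\end{proof}

\section{Solutions of the perturbed system with zero initial data}

We now turn the mode $z$ into a family of solutions of (2.6), in a setting which covers both main theorems. Fix $\sigma\ge\sigma_0$. Let $\Omega$ be a domain containing $\overline{B_2}$, let $b$ be as in Section 2, and assume that
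\begin{equation*}
b-v\in L^\infty(0,\infty;W^{1,\infty}(\R^2)),\qquad\|F_0(t)\|_2\le C_kt^k\quad\text{for all }t>0,\ k\ge0.\tag{5.1}
\end{equation*}
By (2.2), Proposition 2.2 applies to $b$ for every $T$.

\begin{thm}
For each $\varepsilon\in\R$, the system (2.6) in $\Omega$ with $F=F_0$ has a solution $w^\varepsilon$ which belongs to $\E(0,T)$ for all $T>0$ and satisfies, as $t\to0$,
\begin{equation*}
\|w^\varepsilon\|_2+t^{\frac14}\|w^\varepsilon\|_4=O(t^a),\qquad\|w^\varepsilon-\varepsilon z\|_{L^2(B_1)}=O(t^{a+\frac14}).\tag{5.2}
\end{equation*}
No two of these solutions agree on any interval $(0,\delta)$. If $F_0=0$, then $w^0=0$.
\end{thm}

Put $\beta=a+1/4$ and, for $T\le1$,
\[
\|y\|_X=\sup_{0<t\le T}t^{-\beta}\big(\|y(t)\|_2+t^{\frac14}\|y(t)\|_4\big),\qquad[F]=\sup_{0<t\le T}t^{\frac12-\beta}\|F(t)\|_2.
\]
Let $X$ be the Banach space of all $y\in C([0,T];L^2_\sigma(\Omega))$ with $\|y\|_X<\infty$. The proof rests on a linear estimate in $X$ and on a truncation of $z$.

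\begin{lem}
There exist $T_0\in(0,1]$ and $C$ such that the following holds for $T\le T_0$. For each $F$ with $[F]<\infty$, the system (2.5) has a solution $\mathcal KF\in\E(0,T)$, depending linearly on $F$, with $\|\mathcal KF\|_X\le C[F]$.
\end{lem}

\begin{proof}
Let $U_\Omega(t,s)$ be the solution operator of (2.5) in $\Omega$ with the given $b$ and $F=0$. We first show that, for some $T_0$,
\begin{equation*}
\|U_\Omega(t,s)\|\le C(t/s)^{a+\frac18}\quad\text{for }0<s\le t\le T_0.\tag{5.3}
\end{equation*}
By (4.1), we can fix a power $\Lambda>1$ of $\lambda^2$ with $2+\|U(\Lambda,1)\|^2\le\Lambda^{2a+1/4}$. Let $s_n=\lambda^{-2n}$. We claim that
\begin{equation*}
\limsup_{n\to\infty}\|U_\Omega(\Lambda s_n,s_n)\|^2\le1+\|U(\Lambda,1)\|^2.\tag{5.4}
\end{equation*}
For each $n$, take a real solution on $[s_n,\Lambda s_n]$ with norm one at time $s_n$. Rescale it to a solution $w_n$ in $\lambda^n\Omega\times(1,\Lambda)$. The rescaled coefficient is
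\[
b_n=v+\lambda^{-n}(b-v)(\lambda^{-n}x,\lambda^{-2n}t),
\]
and $b_n-v\to0$ in $L^\infty W^{1,\infty}$. Any subsequence has a further subsequence along which $w_n(1)\rightharpoonup f$, with $\|f\|_2\le1$. Let $w=U(\cdot,1)f$. Proposition 2.3 and the decay (2.2) of $\nabla v$ give
\[
\int_1^\Lambda\!\!\int(w_n\cdot\nabla b_n)\cdot w_n\ \longrightarrow\ \int_1^\Lambda\!\!\int(w\cdot\nabla v)\cdot w.
\]
We use (2.7) for $w_n$, lower semicontinuity, and then (2.7) for $w$:
\begin{align*}
\limsup\|w_n(\Lambda)\|_2^2&\le1-2\int_1^\Lambda\|\nabla w\|_2^2-2\int_1^\Lambda\!\!\int(w\cdot\nabla v)\cdot w\\
&=1+\|w(\Lambda)\|_2^2-\|f\|_2^2.
\end{align*}
This proves (5.4). Hence $\|U_\Omega(\Lambda s_n,s_n)\|\le\Lambda^{a+1/8}$ for large $n$. Multiplying these bounds, and using (2.8) on the two incomplete intervals at the ends, we obtain (5.3).

Now let $t_j=2^{-j}T$ for $j\ge0$. Let $y_j$ be the solution of (2.5) which vanishes for $t\le t_{j+1}$ and whose source is $F$ restricted to $t_{j+1}<t\le t_j$. By (2.8) on $[t_{j+1},t_j]$ and (5.3) afterwards,
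\[
\|y_j(t)\|_2\le C[F]\,t_j^{\beta}(t/t_j)^{a+\frac18}=C[F]\,t^{a+\frac18}t_j^{\frac18}\quad\text{for }t>t_{j+1}.
\]
Only indices with $t_j<2t$ contribute at time $t$. So $\mathcal KF=\sum_jy_j$ converges uniformly in $L^2$, and $\sum_j\|y_j(t)\|_2\le C[F]t^\beta$. Since $t^{2\beta-1}$ is integrable, (2.7) shows that the partial sums are bounded in $L^2(0,T;H^1)$. Thus $\mathcal KF\in\E(0,T)$ solves (2.5). The $L^4$-bound follows from (2.9).
\end{proof}

Fix a radial $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$.

\begin{lem}
There is $\tilde z\in\E(0,1)$, supported in $B_2$ and equal to $z$ in $B_1$, which satisfies (4.2) and solves (2.5) in $\Omega$ with a source $F=F_1$ such that
\[
\|F_1(t)\|_2\le Ct^a(1+|\log t|)^{\frac12}\quad\text{for }0<t\le1.
\]
\end{lem}

\begin{proof}
Take $\eta\in C_c^\infty(B_2\setminus\overline{B_1})$ with $\int\eta=1$. Write $z=\nabla^\perp\psi$ with $\int\eta\psi\dd x=0$, and set $\tilde z=\nabla^\perp(\chi\psi)$. By the Poincar\'e and Sobolev inequalities, $\|\psi\|_{L^4(B_2)}\le C\|z\|_2$. Hence $\tilde z\in\E(0,1)$, and $\tilde z$ satisfies (4.2).

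Let $G=v\otimes z+z\otimes v$ and $\Phi=-\Delta^{-1}\curl\D G$. In $\R^2$ we have $(\partial_t-\Delta)z=-\p\D G=\nabla^\perp\Phi$. Therefore $(\partial_t-\Delta)\psi=\Phi+k(t)$, and the normalization of $\psi$ gives $k=\int(\nabla\eta\cdot\nabla\psi-\eta\Phi)\dd x$. It follows that
\[
(\partial_t-\Delta)\tilde z+\p\D G=\nabla^\perp E,\qquad E=(\chi-1)\Phi+\chi k-2\nabla\chi\cdot\nabla\psi-\psi\Delta\chi.
\]
The map $G\mapsto\Phi$ is bounded on $L^2$, and its kernel is $O(|x|^{-2})$ off the origin. Splitting $G$ at $|x|=1/2$ and using (2.2), we get
\[
\|\Phi\|_{L^2(|x|>1)}\le C\big(\|G\|_{L^2(|x|>1/2)}+\|G\|_{L^1(B_{1/2})}\big)\le C(1+|\log t|)^{\frac12}\|z\|_2.
\]
Hence $\|E\|_2$ obeys the same bound. Moreover,
\[
b\otimes\tilde z-v\otimes z=(b-v)\otimes\tilde z+v\otimes(\tilde z-z)
\]
has $L^2$-norm at most $C\|z\|_2$, because $\tilde z-z$ vanishes in $B_1$. We take for $F_1$ the sum of $b\otimes\tilde z+\tilde z\otimes b-G$ and the antisymmetric matrix whose divergence is $\nabla^\perp E$.
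\end{proof}

\begin{proof}[Proof of Theorem 5.1]
The field $w=\varepsilon\tilde z+y$ solves (2.6) on $(0,T)$ if
\[
y=\Psi(y):=\mathcal K\big(F_0-\varepsilon F_1-(\varepsilon\tilde z+y)\otimes(\varepsilon\tilde z+y)\big).
\]
By (5.1) and Lemma 5.3, $[F_0]+[F_1]\le CT^{1/8}$. For $\|y\|_X\le1$ we have $\|\varepsilon\tilde z+y\|_4\le C_\varepsilon t^{a-1/4}$. H\"older's inequality and Lemma 5.2 now give, on the unit ball of $X$,
\[
\|\Psi(y)\|_X\le C_\varepsilon\big(T^{\frac18}+T^{a-\frac14}\big),\qquad\|\Psi(y_1)-\Psi(y_2)\|_X\le C_\varepsilon T^a\|y_1-y_2\|_X.
\]
Since $a\ge1$, the map $\Psi$ is a contraction of this ball for small $T=T(\varepsilon)$. Its fixed point gives a solution $w^\varepsilon\in\E(0,T)$ with (5.2). The fixed point is zero if $F_0=0$ and $\varepsilon=0$. Proposition 2.2 continues $w^\varepsilon$ from time $T$ to all later times. For $\varepsilon\ne\varepsilon'$, (5.2) and (4.3) give
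\[
\limsup_{t\to0}t^{-a}\|w^\varepsilon(t)-w^{\varepsilon'}(t)\|_{L^2(B_1)}>0.\qedhere
\]
\end{proof}

\section{Non-uniqueness in the plane and in domains}

It remains to choose $b$ and to add it back to $w^\varepsilon$.

\begin{proof}[Proof of Theorem 1.1]
Apply Theorem 5.1 with $\Omega=\R^2$, $b=v$ and $F_0=0$, and set $u^\varepsilon=v+w^\varepsilon$. Since $v\cdot\nabla v$ is a gradient, $u^\varepsilon$ solves the Navier-Stokes equations for $t>0$. By (2.2), it is locally square integrable up to $t=0$. It tends to $u_*$ in $L^1_{\rm loc}$ as $t\to0$. Hence it is a solution of (1.1).

The $L^2$- and $L^4$-bounds in (1.4) are contained in (5.2), as $a\ge1$. For the $L^\infty$-bound we use Duhamel's formula on $[t/2,t]$, with $F=v\otimes w^\varepsilon+w^\varepsilon\otimes v+w^\varepsilon\otimes w^\varepsilon$ and
\[
\|e^{t\Delta}\p\D F\|_q\le Ct^{-\frac12-\frac1p+\frac1q}\|F\|_p.
\]
From $\|F\|_2=O(t^{a-1/2})$ we get $\|w^\varepsilon\|_8=O(t^{a-3/8})$. This gives $\|F\|_4=O(t^{a-3/4})$, and then $\|w^\varepsilon\|_\infty=O(t^{a-1/2})$. Away from $t=0$, the field $v$ is bounded with all its derivatives. So $w^\varepsilon$ is smooth there by the usual regularity theory for planar solutions in the energy class.
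\end{proof}

\begin{proof}[Proof of Theorem 1.3]
A rescaling by a power of $\lambda$ leaves $u_*$ unchanged. We may therefore assume that $B_7\subset\Omega$. With $\chi$ as in Section 5, set
\[
b=\chi(\cdot/3)\,e^{t\Delta}(\chi u_*).
\]
For $t>0$ this field is smooth, circular and supported in $B_6$. In particular it is solenoidal, and $b\cdot\nabla b$ is a gradient. As $t\to0$, it converges to $\chi u_*$ in $L^p$ for $1\le p<2$. We have
\[
v-b=e^{t\Delta}\big((1-\chi)u_*\big)+\big(1-\chi(\cdot/3)\big)e^{t\Delta}(\chi u_*).
\]
Both terms are bounded in $W^{1,\infty}$, uniformly in $t$. For the first, note that $(1-\chi)u_*\in W^{1,\infty}$. For the second, $\chi u_*$ is integrable and supported at distance at least one from $\{|x|\ge3\}$.

For the same reason, $f=(\partial_t-\Delta)b$, which is supported in $\{3\le|x|\le6\}$, satisfies $|f|\le C_kt^k$ for all $k\ge0$. Writing $f=f_1(|x|,t)x^\perp$, we have
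\[
f=-\nabla^\perp\int_{|x|}^\infty rf_1(r,t)\dd r=-\D F_0,
\]
with $F_0$ supported in $\overline{B_6}$ and $|F_0|\le C_kt^k$. Thus (5.1) holds.

Let $w^\varepsilon$ be given by Theorem 5.1. As before, $u^\varepsilon=b+w^\varepsilon$ solves (1.1), now with $u_0=\chi u_*$. It lies in $\E(s,T)$ for $0<s<T$, so it satisfies the energy equality there. Since $|b|\le C/(|x|+\sqrt t)$ for $t\le1$, the assertions for $t\le1$ follow from Theorem 5.1. For $t\ge1$ we have $\|u^\varepsilon(t)\|_{L^{2,\infty}}\le C\|u^\varepsilon(1)\|_2$.
\end{proof}

\begin{rems}
(i) (Loss of symmetry) In Theorem 1.1, a solution $u^\varepsilon$ with $\varepsilon\ne0$ is not circular on any interval $(0,\delta)$. Otherwise $w^\varepsilon$ would solve the heat equation there, in the energy class and with zero initial value, and so would vanish.

\noindent
(ii) (Stability for finite energy) The classical uniqueness proof shows that two solutions in $\E(s,t)$ satisfy
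\[
\|u(t)-\tilde u(t)\|_2\le\exp\big(C\|u(s)\|_2^2\big)\|u(s)-\tilde u(s)\|_2.
\]
In no domain can the square in the exponent be replaced by a smaller power. Indeed, take two solutions from Theorem 1.3 and a time $t$ at which they differ. As $s\to0$, we have $\|u(s)-\tilde u(s)\|_2=O(s)$, while $\|u(s)\|_2^2=O(|\log s|)$.
\end{rems}

\appendix

\section{The profile for large frequency}

We prove (2.3) by a Mellin-Barnes representation. Write $\int_{(d)}$ for the integral along the line $\re\zeta=d$, oriented upwards. For $d>0$ and $X>0$,
\begin{equation*}
e^{-X}=\frac1{2\pi i}\int_{(d)}\Gamma(\zeta)X^{-\zeta}\dd\zeta.\tag{A.1}
\end{equation*}
Insert (A.1) with $d=1/2$ and $X=y\kappa^2r^2/4$ into (2.4) at $t=\kappa^{-2}$. The double integral converges absolutely, and the integral in $y$ equals $\Gamma(\alpha-\zeta)\Gamma(2-\alpha)/\Gamma(2-\zeta)$. We replace $\zeta$ by $\alpha-\zeta$ and note that $2-\alpha=\bar\alpha$. This gives
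\begin{gather*}
Z_\kappa(r)=\frac{r^{-2+i\kappa}}{2\pi i}\int_{(1/2)}\Gamma(\zeta)\,\omega_\kappa(\zeta)\,r^{2\zeta}\dd\zeta,\tag{A.2}\\
\omega_\kappa(\zeta)=\Big(\frac\kappa2\Big)^{2\zeta}\frac{\Gamma(\alpha-\zeta)\,\Gamma(\bar\alpha)}{\Gamma(\alpha)\,\Gamma(\bar\alpha+\zeta)}.
\end{gather*}
By (A.1), the function $\rho(r)r^{i\kappa}$ is given by the same formula with $\omega_\kappa$ replaced by $1$, on any line $\re\zeta=d>0$.

For fixed $\zeta$, Stirling's formula gives $\omega_\kappa(\zeta)=(\kappa/2)^{2\zeta}|\alpha|^{-2\zeta}(1+o(1))\to1$ as $\kappa\to\infty$. To dominate $\omega_\kappa$, let $\xi\in\R$ and $Y=\xi+\kappa/2$. The functional equation of $\Gamma$ and the inequality $\kappa/2\le|Y|+|\xi|$ yield
\begin{align*}
|\omega_\kappa(\tfrac12+i\xi)|&=\frac{\kappa/2}{|\frac12+iY|}\le1+2|\xi|,\\
|\omega_\kappa(\tfrac32+i\xi)|&=\frac{(\kappa/2)^3}{|\frac12+iY|^2\,|\frac32+iY|}\le(1+2|\xi|)^3.
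\end{align*}
Since $\Gamma$ decays exponentially on vertical lines, dominated convergence shows that
\[
\delta_\kappa:=\max_{d\in\{1/2,\,3/2\}}\int_\R|\Gamma(d+i\xi)|\,|\omega_\kappa(d+i\xi)-1|\dd\xi\longrightarrow0.
\]
For $r\ge1$, (A.2) gives $|Z_\kappa(r)-\rho(r)r^{i\kappa}|\le\delta_\kappa/r$.

For $r\le1$ we move the line of integration to $\re\zeta=3/2$. This is permitted because, for fixed $\kappa$, the integrand decays exponentially in the strip between the two lines. The only pole in the strip is $\zeta=\alpha$. Its contribution to $Z_\kappa(r)$ has modulus $(\kappa/2)^2|\Gamma(\alpha)|$. Hence
\[
|Z_\kappa(r)-\rho(r)r^{i\kappa}|\le\delta_\kappa r+(\kappa/2)^2\,|\Gamma(1-i\kappa/2)|.
\]
The last term tends to zero exponentially as $\kappa\to\infty$, and (2.3) follows.\qed

\end{document}
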